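\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\P{\mathbf P}
\def\E{\mathbf E}
\def\Q{\mathbf Q}
\def\ep{\varepsilon}

\title{On triangulations invariant under edge contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform infinite planar triangulation is an exact fixed point of a local renormalization procedure: every vertex merges into a random neighbour, at an explicit rate which depends only on its degree. On large Boltzmann triangulations, running this procedure for a time $t$ divides the volume by $e^{4t/5}$ and all macroscopic distances by $e^{t/5}$, so that it acts on the Brownian sphere as a dilation. With another rate, the same procedure preserves the critical geometric Galton--Watson tree conditioned to survive.
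\end{abstract}

\section{Introduction}

Can one coarse-grain a random planar triangulation by a local rule without changing its law? For the triangular lattice, it is enough to pass to a sublattice. The uniform infinite planar triangulation (UIPT) of Angel and Schramm \cite{AS} has no sublattices, and one might expect its scale invariance to be only asymptotic. It is in fact exact. Here is an informal version of our main results, Theorems~\ref{th:uipt} and~\ref{th:scaling}.

\begin{theorem*}
Let every vertex of degree $d$ merge into a uniformly chosen neighbour at rate
\begin{equation}\label{eq:r}
r(d)=\frac{27}{4}\int_0^1\frac{z^{d+1}}{(4-3z)^{5/2}}\,dz .
\end{equation}
This process preserves the law of the UIPT. On large random triangulations, it acts asymptotically as a dilation.
\end{theorem*}

The invariance comes from a balance identity which reduces to Euler's formula. The statement on distances comes from a law of large numbers along geodesics.

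Our starting point is the work of H\'enard and Maillard \cite{HM} on a question of Benjamini, who asked for a random tree together with a random coarse-graining operation preserving its law. They classified the trees which are invariant when edges are contracted independently, and pointed out that critical Galton--Watson trees conditioned to survive do not belong to this class. We show that letting the contraction rate depend on the degrees is enough to reach the standard models of random geometry, both for trees (Theorem~\ref{th:trees}) and in two dimensions.

Real-space renormalization of random triangulations has been studied by physicists since the 1990s. The proposals include the removal of baby universes \cite{JKK}, block transformations \cite{Renken} and, closest to our rule, the node decimation of Thorleifsson and Catterall \cite{TC}. These schemes were investigated numerically; see also \cite{BSPG} for critical trees. To our knowledge, no local coarse-graining has been proved to preserve the UIPT.

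The closest rigorous results are the growth schemes which couple uniform objects of consecutive sizes, due to R\'emy \cite{Remy} and Luczak and Winkler \cite{LW} for trees, and to Caraceni and Stauffer \cite{CS} for planar maps. In \cite{CS}, a uniform simple triangulation is enlarged by two adjacent triangles, whose position is chosen through an encoding of the whole map. Our rule does not depend on the size of the map, and makes sense in infinite volume. Theorem~\ref{th:scaling} is in the spirit of the results of Curien and Le Gall \cite{CLG} on local modifications of distances. Like them, we use Krikun's skeleton decomposition \cite{Krikun}.

\subsection*{Definitions and statements of the results}

All triangulations are \emph{simple} (type III): they have no loops and no multiple edges. They are either finite triangulations of the sphere, with $|T|\ge3$ vertices, or locally finite, one-ended triangulations of the plane. They are rooted at a corner, which determines a root vertex, a root edge and a root face. A finite triangulation has $6|T|-12$ corners.

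We denote by $U^n$ a uniform rooted triangulation with $n$ vertices. The UIPT is the local limit of $U^n$. The \emph{critical Boltzmann measure} is the finite measure
\[
\nu(T)=x^{|T|-3},\qquad x=27/256,
\]
and $\nu_N$ is the probability measure obtained by conditioning it on $|T|\ge N$.

Contracting an edge of a separating triangle creates a double edge. In order to remain among simple triangulations, we contract the content of the triangle as well.

\begin{definition}\label{def:absorb}
Let $uv$ be an edge of $T$. If $T$ is finite, suppose that $uv$ is not on the root face. The paths $ucv$, where $c$ ranges over the common neighbours of $u$ and $v$, cut the surface into quadrilaterals. Let $uavb$ be the one which contains the root face if $T$ is finite, and the unbounded one if $T$ is infinite. The \emph{absorption of $u$ by $v$} keeps this quadrilateral and discards the rest, namely the triangles $uva$ and $uvb$ with their contents. It then identifies $u$ with $v$, $ua$ with $va$, and $ub$ with $vb$. The merged vertex is called $v$.
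\end{definition}

The result is again a simple triangulation. As a graph, it arises by contracting the connected set made of $u$, $v$ and the discarded vertices. If $uv$ lies on no separating triangle, this is ordinary edge contraction. The faces in the kept quadrilateral, and their corners, are said to \emph{survive}.

\begin{definition}\label{def:process}
In the \emph{contraction process} $(T_t)_{t\ge0}$, every vertex of current degree $d$ is absorbed at rate $r(d)$ by a uniformly chosen neighbour. We write $\pi_t(v)$ for the vertex of $T_t$ into which a vertex $v$ of $T_0$ has been merged. The fibres of $\pi_t$ are called \emph{cells}, and $d_t$ is the graph distance of $T_t$. We denote by $\zeta$ the time at which the root face disappears. For finite triangulations, this happens when one of its edges is chosen; the process is then killed, and we set $|T_t|=0$ for $t\ge\zeta$.
\end{definition}

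We will see that $0<r(d)<1$. For instance, $r(3)=173/270$, and $r(d)\sim27/(4d)$. In infinite volume, the process is defined for short times by allowing only finitely many vertices to move and passing to the limit. This construction is then iterated.

\begin{theorem}\label{th:uipt}
Let $T_0$ be the UIPT. Almost surely, the contraction process is defined at all times and all cells are finite. For every $t\ge0$ we have $\P(\zeta>t)=e^{-4t/5}$, and conditionally on $\zeta>t$, the triangulation $T_t$ has the law of the UIPT.
\end{theorem}

The conditioning only serves to root $T_t$ at a typical face. The next theorem shows that the process is a renormalization in the geometric sense: it changes the scale and preserves the shape.

\begin{theorem}\label{th:scaling}
Fix $t>0$. Let $T_0$ have law $\nu_N$, and condition on the event $|T_t|\ge N$, which has probability $e^{-2t}$. Then, in probability as $N\to\infty$,
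\[
\frac{|T_t|}{|T_0|}\to e^{-4t/5}
\qquad\text{and}\qquad
N^{-1/4}\max_{v,w\in T_0}\big|d_t(\pi_tv,\pi_tw)-e^{-t/5}d_0(v,w)\big|\to0 .
\]
\end{theorem}

Consequently $(T_0,|T_0|^{-1/4}d_0)$ and $(T_t,|T_t|^{-1/4}d_t)$ are asymptotically isometric, and approximate the same Brownian sphere. The constants $4/5$ and $1/5$ come from separate computations. Their ratio is the dimension of the Brownian sphere, as it has to be.

Both theorems rest on an exact statement in finite volume, which also explains the choice of $r$.

\begin{theorem}\label{th:finite}
Let $(P_t)$ be the semigroup of the killed contraction process on finite triangulations. Then
\[
\nu P_t=e^{-2t}\nu\qquad\text{for all }t\ge0 .
\]
Conversely, if the process defined by a bounded rate function $\tilde r$ on $\{2,3,\dots\}$ satisfies $\nu P_t=e^{-\lambda t}\nu$ for all $t$, then $\tilde r=(\lambda/2)r$.
\end{theorem}

We finally return to trees, where absorption is just the contraction of an edge. The local limit of uniform plane trees, rooted at an oriented edge, is the critical geometric Galton--Watson tree conditioned to survive. In this setting, $\zeta$ is the time at which the root edge is contracted.

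\begin{theorem}\label{th:trees}
Let $T_0$ be this infinite tree, and let every vertex of degree $d$ be absorbed by a uniformly chosen neighbour at rate
\[
4d\int_0^1\frac{z^{d-1}(1-z)}{(2-z)^2}\,dz .
\]
Then $\P(\zeta>t)=e^{-2t/3}$, and conditionally on $\zeta>t$, the tree $T_t$ has the law of $T_0$.
\end{theorem}

We do not address the uniqueness of these fixed points, nor their domains of attraction.

\subsection*{Overview of the paper}

Theorem~\ref{th:finite} is proved in Section~\ref{sec:finite}, by identifying the time reversal of the contraction process. In Section~\ref{sec:infinite}, we show that for short times the process is confined to finite regions which evolve autonomously, and we deduce Theorem~\ref{th:uipt}.

Sections~\ref{sec:geodesics} and~\ref{sec:scaling} contain the proof of Theorem~\ref{th:scaling}. Since the law of the triangulation is known at all times, it is enough to study the instantaneous rate of change of a distance in a single random triangulation. This is done in Section~\ref{sec:geodesics}, and the result is integrated over time in Section~\ref{sec:scaling}.

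Trees are treated in Section~\ref{sec:trees}. The appendix states the known results that we use and proves three counting estimates. Throughout, $C$ is a constant whose value may change.

\section{The contraction process: finite triangulations (proof of Theorem~\ref{th:finite})}
\label{sec:finite}

We use the notation
\[
s=s(z)=\sqrt{1-3z/4},\qquad\text{so that}\quad z=\tfrac43(1-s^2),\quad 1-z=\tfrac13(4s^2-1).
\]
Let $\ell(T)+2$ be the degree of the root vertex of $T$. Removing this vertex leaves a triangulation of an $(\ell(T)+2)$-gon. By Fact~\ref{fact:count} and integration of the Catalan series,
\begin{equation}\label{eq:W}
W(z):=\sum_T\nu(T)z^{\ell(T)}=\sum_{\ell\ge0}\Pi_{\ell+2}(xz)^\ell=\frac{4(1+2s)}{3(1+s)^2},\qquad |z|\le\tfrac43 .
\end{equation}
Define
\[
\psi(z)=\frac{(2s-1)(1+s)^2}{4s^3}=\frac12+\frac3{4s}-\frac1{4s^3},
\qquad\text{so that}\quad 1-\psi(z)=\frac{(1-s)^2(1+2s)}{4s^3}.
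\]
We have $\psi(0)=1$, $\psi(1)=0$ and $-\psi'(z)=\frac{27}4z(4-3z)^{-5/2}$. Hence $r(d)$ is the $d$-th moment of a probability density on $[0,1]$. Integrating by parts, the rate of absorption along a given edge is
\begin{equation}\label{eq:g}
g(d):=\frac{r(d)}d=\int_0^1z^{d-1}\psi(z)\,dz .
\end{equation}
Since $xz^2W^2=(1-s)^2(1+2s)^2/(3(1+s)^2)$, the function $\psi$ satisfies
\begin{equation}\label{eq:key}
xz^2W^2\psi=(1-z)(1-\psi),\qquad
\int_0^1\psi\,dz=\frac83\int_{1/2}^1\Big(\frac s2+\frac34-\frac1{4s^2}\Big)ds=\frac56 .
\end{equation}

We now describe the inverse of an absorption. Take a vertex $w$ of a finite triangulation $T'$, an ordered pair $(a,b)$ of distinct neighbours of $w$, and two finite rooted triangulations $\Delta_1,\Delta_2$. Let $j$ be the number of corners of $w$ met when turning counterclockwise from $wa$ to $wb$; we call $j$ the \emph{angle}. Cut along the path $awb$. This splits $w$ into a vertex $u$, which carries these $j$ corners, and a vertex $v$. Draw the edge $uv$ across the hole. Fill the triangles $uva$ and $uvb$ with $\Delta_1$ and $\Delta_2$, deprived of their root faces and with their root vertices at $u$. We call this a \emph{splitting}.

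The resulting triangulation $T$ is simple, and absorbing $u$ by $v$ gives back $T'$. Every absorption leading to $T'$ arises from exactly one splitting. Moreover,
\[
\nu(T)=\nu(T')\,x\,\nu(\Delta_1)\nu(\Delta_2),\qquad \deg u=j+2+\ell(\Delta_1)+\ell(\Delta_2).
\]
The \emph{splitting process} performs each splitting at rate $g(\deg u)\,\nu(T)/\nu(T')$. By \eqref{eq:g} and \eqref{eq:key}, the total rate associated with a triple $(w,a,b)$ of angle $j$ is
\begin{equation}\label{eq:beta}
\beta_j=\int_0^1xz^{j+1}W^2\psi\,dz=\int_0^1z^{j-1}(1-z)(1-\psi)\,dz .
\end{equation}

\begin{lemma}\label{lem:balance}
A vertex of degree $d$ splits at total rate $r(d)+d/6-1$. The total jump rates $L(T)$ of the contraction process, killing included, and $L^*(T)$ of the splitting process satisfy $L(T)=L^*(T)+2$.
\end{lemma}

\begin{proof}
For each $1\le j<d$ there are $d$ pairs of angle $j$, and
\[
d\sum_{j=1}^{d-1}\beta_j=d\int_0^1(1-z^{d-1})(1-\psi)\,dz=\frac d6-1+r(d).
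\]
Euler's formula gives $\sum_w(\deg w/6-1)=-2$.
\end{proof}

The next lemma is the usual time-reversal criterion for stationarity \cite{Kelly}, in the presence of killing.

\begin{lemma}\label{lem:reversal}
Start the contraction process from the measure $\nu$ and restrict it to $\{\zeta>t\}$. The distribution of $(T_{t-\tau})_{0\le\tau\le t}$, taken right-continuous, is $e^{-2t}$ times that of the splitting process started from $\nu$.
\end{lemma}

\begin{proof}
The function $g$ is decreasing and summable, and $\sum_T|T|\nu(T)<\infty$. The drift of the number of vertices in the splitting process is therefore at most $C\sum_w\deg w\le C|T|$, so this process does not explode.

Consider a trajectory made of $k$ absorptions, with rates $q_1,\dots,q_k$, and let $q_i^*$ be the rates of the inverse splittings. Its density with respect to the jump times is
\[
\nu(T_0)\prod_iq_i\;\exp\Big(-\int_0^tL(T_\tau)d\tau\Big)
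=e^{-2t}\,\nu(T_t)\prod_iq_i^*\;\exp\Big(-\int_0^tL^*(T_\tau)d\tau\Big),
\]
by the definition of the $q_i^*$ and Lemma~\ref{lem:balance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
The first statement follows from Lemma~\ref{lem:reversal} with $\tau=0$.

For the converse, define $\tilde g$ and $\tilde\beta_j$ from $\tilde r$, and set $h(d)=d\sum_{j<d}\tilde\beta_j-\tilde r(d)$. The total jump rate is $\nu$-integrable, so we may differentiate at $t=0$. This gives $\sum_wh(\deg w)=-\lambda$ for every triangulation. The triangle gives $3h(2)=-\lambda$, and the double pyramids give $2h(d)+dh(4)=-\lambda$ for $d\ge3$. Hence $h(d)=(\lambda/2)(d/6-1)$.

By Lemma~\ref{lem:balance}, the difference $\delta=\tilde g-(\lambda/2)g$ satisfies $\delta(d)=\sum_{j<d}(\tilde\beta_j-(\lambda/2)\beta_j)$. Taking increments in $d$, we get $K(S)\delta=0$, where $S\delta(d)=\delta(d+1)$ and
\[
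K(z)=1-z+xz^2W(z)^2=\frac{4s^3(1+2s)}{3(1+s)^2}.
\]
This function is analytic and has no zero in $|z|<4/3$. Thus $K(S)$ is invertible on bounded sequences, and $\delta=0$.
\end{proof}

\section{The contraction process: infinite triangulations (proof of Theorem~\ref{th:uipt})}
\label{sec:infinite}

We drive the process by independent \emph{clocks}. Each vertex of $T_0$ carries a uniform label and a Poisson process of rate one, whose points have uniform marks in $[0,1]$. Suppose that the clock of $u$ rings while $u$ is present and has degree $d$. If the mark lies in $[(i-1)g(d),ig(d))$ for some $i\le d$, then $u$ is absorbed by its neighbour with the $i$-th smallest label.

Fix a small constant $t_0>0$. A vertex is \emph{silent} if its clock does not ring during $[0,t_0]$. A cycle is \emph{dangerous} if it has at most two silent vertices. An \emph{island} is a finite set $I$ of vertices such that $I$ and $I^c$ are non-empty and connected, and every edge between them has two silent endpoints.

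Suppose for now that only finitely many clocks are active, and keep writing $I$ and $I^c$ for the vertices of these sets which are still present. If $u\in I$ moves before time $t_0$, then all its neighbours are in $I$. So $I^c$, being connected, lies inside one of the quadrilaterals of Definition~\ref{def:absorb}. If this quadrilateral is kept, the move contracts a subset of $I$, no edge incident to $I^c$ changes, and $I$ remains an island. Otherwise all of $I^c$ is discarded, and we say that it is \emph{erased}. The same holds with $I$ and $I^c$ exchanged. We call $I$ \emph{intact} as long as neither set has been erased and the process has not been killed.

The \emph{autonomous evolution} of $I$ uses only the clocks of $I$, and always keeps the quadrilateral containing $I^c$. By the previous paragraph, an island follows its autonomous evolution as long as it is intact. The following lemma controls erasures.

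\begin{lemma}\label{lem:lift}
Suppose that before time $t_0$, a move of a vertex $u$ erases an intact island $I$ and keeps a face $f$. Then $T_0$ contains a dangerous cycle which separates $I$ from $f$. This cycle is disjoint from every island which was intact just before the move and does not contain $u$.
\end{lemma}

\begin{proof}
The island $I$ lies inside one of the discarded triangles, say $uva$. We follow this triangle backwards in time. Consider a cycle just after the absorption of some $u'$ by some $v'$. It lifts to a cycle just before, by replacing $v'$, if it occurs, by $u'$, by $v'$ or by the edge $u'v'$. The lift separates the same surviving faces. Thus $uva$ lifts to a cycle of $T_0$ which separates $I$ from $f$, and all of whose vertices except possibly $v$ and $a$ have moved. This cycle lies in the cells of $u$, $v$ and $a$. These cells do not meet an intact island which does not contain $u$.
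\end{proof}

We write $B_R(\rho)$ for the ball of radius $R$ around the vertex of a corner $\rho$, and $B_R$ if $\rho$ is the root.

\begin{lemma}\label{lem:islands}
If $t_0$ is small enough, the following holds almost surely in the UIPT. For every $R\ge1$ there is an island $I(R)\supset B_R$, which can be determined by inspecting a finite ball and its clocks. For all large $R$, it is not enclosed by a dangerous cycle disjoint from it.
\end{lemma}

\begin{proof}
Call an edge \emph{noisy} if it has an endpoint which is not silent. Suppose that there is an infinite self-avoiding path of noisy edges. Then, for all large $L$, some subtree with $L$ edges contains the root edge and at least $L/3$ non-silent vertices. By Lemma~\ref{lem:peierls}, this has probability at most $C^L2^{L+1}t_0^{L/3}$, which tends to zero if $t_0$ is small.

Hence the set of vertices which are in $B_R$ or joined to it by noisy edges is finite. Adding the finite components of its complement gives an island $I(R)$, because the UIPT has one end. It is determined by any ball which contains it and in which its outer neighbours can be joined to each other without entering it.

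By Lemma~\ref{lem:peierls} again, the expected number of dangerous cycles enclosing the root face is at most $\sum_LC^LL^2t_0^{L-2}<\infty$. For large $R$, all of them lie in $B_R$.
\end{proof}

Activate only the clocks in a finite set $\Lambda$. By Lemmas~\ref{lem:lift} and~\ref{lem:islands}, for large $R$ and every $\Lambda\supset I(R)$, the island $I(R)$ stays intact on $[0,t_0]$. Its evolution then does not depend on $\Lambda$. Letting $\Lambda$ exhaust the vertices defines $(T_t)_{t\le t_0}$. All cells are finite and connected, and $T_t$ is again a one-ended triangulation of the plane.

We next compare this process with the process $(U^n_t)$ started from $U^n$. Fix $t\le t_0$. Let $\rho_0$ be the root of $U^n$ and let $\rho_1,\dots,\rho_k$ be independent uniform corners. Given $R<R'$, let $I_i$ be the island containing $B_R(\rho_i)$ obtained by the above procedure, provided that $B_{R'}(\rho_i)$ suffices to determine it. Let $S_i$ be the event that this is the case and that $\rho_i$ survives the autonomous evolution of $I_i$ up to time $t$. This event depends only on $B_{R'}(\rho_i)$ and its clocks.

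\begin{lemma}\label{lem:coupling}
Fix $k$ and $\ep>0$. If $R$, then $R'$, and then $n$ are chosen large enough, the following holds with probability at least $1-\ep$. The balls $B_{R'}(\rho_i)$ are disjoint and determine the islands $I_i$. If $S_0$ occurs, all these islands are intact at time $t$. If it does not, then $|U^n_t|\le|I_0|$.
\end{lemma}

\begin{proof}
The first claim follows from Fact~\ref{fact:local} and Lemma~\ref{lem:islands}. A cycle which separates the faces of $\rho_0$ and $\rho_i$ and avoids $I_0\cup I_i$ has at least $R$ vertices on each side. By Lemma~\ref{lem:peierls}, the probability that such a cycle is dangerous for some $i$ is at most $CkR^{-1/2}$. Suppose that there is none.

As long as the islands are intact, the root face has its vertices in $I_0$. A move outside $I_0$ therefore does not kill the process and keeps $I_0$. In particular, it does not erase $I_i^c$ for any $i\ge1$, and by Lemma~\ref{lem:lift} it does not erase $I_i$ either. Now consider a move in $I_0$. If the root face survives it in the autonomous evolution, then the root face and $I_0^c$ lie in the same quadrilateral, which is kept. Otherwise the process is killed or $I_0^c$ is erased.
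\end{proof}

A function of a rooted triangulation is \emph{local} if it depends only on a ball of fixed radius.

\begin{corollary}\label{cor:limit}
Let $t\le t_0$, let $(T_t)$ start from the UIPT and set $\theta=\P(\zeta>t)$. For every bounded local function $F$ and every continuous $h$ with $h(0)=0$,
\[
\E\big[F(U_t^n)\,h(|U^n_t|/n)\big]\to h(\theta)\,\E[F(T_t);\,\zeta>t].
\]
\end{corollary}

\begin{proof}
All approximations below become exact as $n$, then $R'$, then $R$ tend to infinity. In the UIPT, with high probability, $S_0$ coincides with $\{\zeta>t\}$, and on this event $F(T_t)$ can be read from the autonomous evolution of $I(R)$.

Let $V$ be the proportion of the corners of $U^n$ which survive until time $t$, so that $V=|U_t^n|/n+o(1)$. By Fact~\ref{fact:local}, the events $S_0,S_1,S_2$ are approximately independent, each of probability approximately $\theta$. Lemma~\ref{lem:coupling} gives $\E[V^j;S_0]\approx\theta^{j+1}$ for $j=0,1,2$. So $V$ is close to $\theta$ on $S_0$, with high probability, and it is close to $0$ on $S_0^c$. Finally, on $S_0$, the value $F(U^n_t)$ is read with high probability from the autonomous evolution of $I_0$.
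\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uipt}]
Let $t\le t_0$ and let $F\ge0$ be bounded and local. Since the size can only decrease, Theorem~\ref{th:finite} gives
\[
e^{-2t}\nu_N(F)=\sum_{n\ge N}\nu_N(|T|=n)\,\E\big[F(U^n_t);\,|U^n_t|\ge N\big].
\]
By Fact~\ref{fact:count}, $\nu_N(|T|\ge aN)\to a^{-3/2}$ for $a\ge1$. Letting $N\to\infty$ and using Corollary~\ref{cor:limit}, we obtain
\begin{equation}\label{eq:theta}
e^{-2t}\,\E[F(T_0)]=\theta^{3/2}\,\E[F(T_t);\,\zeta>t].
\end{equation}
The choice $F=1$ gives $\theta=e^{-4t/5}$, and \eqref{eq:theta} is then the theorem for $t\le t_0$.

It remains to restart the construction. We need that, with fresh clocks, $T_{t_0}$ is almost surely exhausted by islands which are not enclosed by dangerous cycles disjoint from them. This property does not involve the root, and we have just shown that it holds if the root survives. Like $U^n$, the UIPT is invariant under moving the root to the next corner of its vertex or of its face. So the property holds as soon as some corner survives, which is always the case. Induction over time intervals of length $t_0$ completes the proof.
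\end{proof}

\section{The rate at which geodesics are stretched}
\label{sec:geodesics}

Consider a finite triangulation with two marked corners, at vertices $o$ and $y$, and let $D$ be their distance. The corners persist in a splitting. Since absorptions do not increase distances, and since a geodesic visits the split vertex at most once, a splitting increases $D$ by $0$ or $1$. Let $\Phi$ be the total rate of the splittings which increase $D$.

Under $\Q_N$, the triangulation has law $\nu_N$ and the two corners are independent and uniform. By invariance under re-rooting, we may take the first one to be the root. From now on, $m=N^{1/4}$. This section is devoted to the following result.

\begin{proposition}\label{prop:static}
For every $K>0$, we have $\E_{\Q_N}\big[\,|\Phi-D/5|;\,D\le Km\big]=o(m)$.
\end{proposition}

Let $G_k$ be the set of vertices at distance $k$ from $y$ which lie on a geodesic from $y$ to $o$. Splitting a vertex can increase $D$ only if this vertex lies on all geodesics. Hence
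\[
\Phi=\varphi_0+\dots+\varphi_D,
\]
where $\varphi_k=0$ unless $G_k$ is a single vertex $w$. In that case $\varphi_k\le\deg w$ by Lemma~\ref{lem:balance}.

Suppose that $G_k=\{w\}$ with $0<k<D$. After a splitting of $w$ into $u$ and $v$, a path of length $D$ between the corners must project to a geodesic. So such a path exists if and only if $u$ or $v$ is adjacent to both $G_{k-1}$ and $G_{k+1}$. Therefore
\begin{equation}\label{eq:phi}
\varphi_k=\sum_{(a,b)}\beta_{j(a,b)},
\end{equation}
where $j(a,b)$ is the angle, and the sum is over the ordered pairs such that $wa$ and $wb$ strictly separate, around $w$, the edges leading to $G_{k-1}$ from those leading to $G_{k+1}$.

We study these quantities through the skeleton decomposition \cite{Krikun,CLG}. Since we only need upper bounds on probabilities, an injective encoding is sufficient.

A \emph{slot of width $c\ge1$} is a simple triangulation of a $(c+2)$-gon with a distinguished boundary vertex, its \emph{top}. The other $c+1$ boundary vertices, ordered from left to right, form its \emph{base}. The \emph{trivial slot} has width $0$, and is a single edge from the top to the base. Give a slot of width $c$ with $i$ inner vertices the weight $x^{c+i}(4/3)^{c-1}$. By \eqref{eq:W}, the generating function of the width is
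\[
f(z)=\tfrac34W(\tfrac43z)=1-\big(1+(1-z)^{-1/2}\big)^{-2}.
\]
So the weights form a probability measure, the mean width is $1$, and the trivial slot has probability $3/4$. The iterates of $f$ are
\begin{equation}\label{eq:fk}
f_k(z)=1-\big(k+(1-z)^{-1/2}\big)^{-2}.
\end{equation}

Consider a plane Galton--Watson tree in which each vertex is the top of an independent random slot, its children being the base vertices other than the leftmost one. Let $Z_k$ be the size of generation $k$, so that $\P(Z_k>0)=(k+1)^{-2}$. We build a map by gluing the bases of the slots of generation $k$ end to end into a cycle, whose vertices form generation $k+1$. For $k\ge1$, two consecutive slots and the edge between their tops bound a triangular face. For $k=0$, the two sides of the slot are glued together. If $Z_{k+1}=0$, the cycle degenerates to one additional vertex.

In this map, let $G_0$ consist of the ancestor, and let $G_{k+1}$ be the set of base vertices adjacent to the top in the slots of $G_k$. For $k\ge1$, define $\varphi_k$ by \eqref{eq:phi} if $|G_k|=1$, and set $\varphi_k=0$ otherwise. The formula involves only the cyclic order of edges, so it makes sense even if the map is not simple. Note that $\varphi_k$ depends only on the slots of generations $0,\dots,k$.

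\begin{lemma}\label{lem:skeleton}
Every finite triangulation $T$ with two vertices $y,o$ at distance $D\ge2$ is obtained in this way from a tree with last generation $D-1$, the ancestor being $y$ and the additional vertex being $o$. This tree, with its slots, has probability $\frac34x^{|T|-2}$. The two definitions of $G_k$ agree for $k<D$.
\end{lemma}

\begin{lemma}\label{lem:lln}
Conditionally on $Z_k>0$, we have $(\varphi_1+\dots+\varphi_{k-1})/k\to1/5$ in probability.
\end{lemma}

We first deduce the proposition from these lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Let $X_L$ be the largest sum of degrees along a geodesic of length at most $L$ starting from $o$. Lemma~\ref{lem:peierls} gives $\E X_L^2\le CL^2$. On $\{D\le Km\}$ we have $\Phi\le X_{\lceil Km\rceil}$. By uniform integrability, it is thus enough to prove convergence in probability.

Fix $\ep>0$ and let $L=\lceil\ep m\rceil$. Let $k$ be the largest multiple of $L$ smaller than $D$, with $k=0$ if $D=0$. Then
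\[
|\Phi-D/5|\le|\varphi_1+\dots+\varphi_{k-1}-k/5|+\deg y+X_L+L .
\]
The last three terms have expectation at most $C\ep m$ for large $N$. On $\{D\le Km\}$, the integer $k$ takes at most $K/\ep$ positive values. Fix one of them, and let $H_k$ be the event that the first term exceeds $\ep m$.

The $\Q_N$-probability of a given triangulation with its two corners is at most $Cx^{|T|}N^{3/2}/N=Cm^2x^{|T|}$. The tree of Lemma~\ref{lem:skeleton} determines $(T,o,y)$, and leaves $\deg o\cdot\deg y$ choices for the corners. So for every $K'$,
\[
\Q_N(H_k,\ D>k,\ \deg o\cdot\deg y\le K')\le CK'm^2(k+1)^{-2}\,\P(H_k\mid Z_k>0).
\]
This tends to zero by Lemma~\ref{lem:lln}. Since $\deg o$ and $\deg y$ are tight and $\ep$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
Call the distance to $o$ the height. For $1\le h<D$, consider the union of the closed faces having a vertex of height less than $h$. Its interior is connected, so the component of its complement containing $y$ is bounded by a simple cycle $\gamma_h$. The vertices of $\gamma_h$ have height $h$, and those strictly on the side of $y$ have larger height. On the side of $o$, each edge of $\gamma_h$ bounds a face whose third vertex lies on $\gamma_{h-1}$, where $\gamma_0=\{o\}$.

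Removing these faces from the region between $\gamma_h$ and $\gamma_{h-1}$ leaves one slot at each vertex of $\gamma_h$. It is trivial exactly when the two neighbouring faces have the same third vertex, because $T$ is simple. Every edge from a vertex of $\gamma_h$ to a vertex of height $h-1$ joins the top of the corresponding slot to its base. Finally, cutting along an edge from $y$ to $\gamma_{D-1}$ turns the disc bounded by $\gamma_{D-1}$ into a slot with top $y$.

This gives the tree, with $\gamma_{D-k}$ as generation $k$, and identifies the sets $G_k$. In a finite tree, the numbers $c-1$ sum to $-1$. The numbers $c+i$ sum to $|T|-2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lln}]
\emph{Step 1: a model with independent layers.} Let $(\omega_k(i))_{k\ge0,\,i\in\mathbb Z}$ be independent random slots. Given $M_0\ge1$, let $M_{k+1}$ be one plus the total width of $\omega_k(1),\dots,\omega_k(M_k)$. This is the number of base vertices of these slots when they are placed side by side. By \eqref{eq:fk},
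\[
\E[z^{M_k-1}]=f_k(z)^{M_0}\prod_{j=1}^{k-1}f_j(z)\longrightarrow\frac1{1+\sqrt{1-z}},
\]
since the product telescopes. So $(M_k)$ is an irreducible, positive recurrent Markov chain.

Suppose that $M_{k+1}=1$. Then the $M_k$ slots are trivial and have a common base vertex $w$. The edges around $w$ form four consecutive blocks. The first consists of these $M_k$ trivial slots. The third consists of the $O$ edges at the top of $\omega_{k+1}(1)$, the slot of $w$. Between them lie $A$ edges on the left and $A'$ on the right. Here $A$ is the number of trivial slots at the beginning of the sequence $\omega_k(0),\omega_k(-1),\dots$, plus the degree of the rightmost base vertex in its first non-trivial slot. The number $A'$ is defined symmetrically. In accordance with \eqref{eq:phi}, set
\[
\tilde\varphi_{k+1}=\mathbf 1_{\{M_{k+1}=1\}}\sum_{i=1}^A\sum_{i'=1}^{A'}\big(\beta_{M_k-1+i+i'}+\beta_{O-1+i+i'}\big).
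\]
By the ergodic theorem for Markov chains, the averages of the $\tilde\varphi_k$ converge almost surely to their stationary mean $\kappa$.

\emph{Step 2: $\kappa=1/5$.} We first compute $Y(z)=\E[z^{O-1}]$. Cut a slot along all edges from its top to its base. Removing the top from a piece of width $c$ and top degree $j+1$ leaves an arbitrary simple triangulation of a $(j+c)$-gon. With $\alpha=4/3$, the pieces therefore have generating function
\[
\sum_{j,c\ge1}\Pi_{j+c}\,x^{j+c-1}\alpha^cz^j=x\alpha z\,\frac{\alpha W(\alpha)-zW(z)}{\alpha-z}=\frac{1-s}2 .
\]
Summing over sequences of pieces gives $Y(z)=\frac34\big(1-\frac{1-s}2\big)^{-1}=\frac3{2(1+s)}$. Given the width of a slot, all its boundary vertices have the same degree distribution. Hence
\[
\E[z^A]=\frac{z\,(Y(z)-3/4)}{1-3z/4}=\frac{(1-s)^2}{s^2}.
\]
In the stationary chain,
\[
\E[z^{M_k-1};M_{k+1}=1]=\tfrac34\,\E[(3z/4)^{M_k-1}]=\tfrac12Y(z),
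\]
and in particular $\P(M_{k+1}=1)=1/2$. The variables $A,A',O$ are independent of each other and of $(M_k,M_{k+1})$. Using \eqref{eq:beta}, and the substitution $u=(1-s)/s$ in the last integral,
\[
\kappa=\int_0^1zY(z)\,\frac{1-\psi(z)}{1-z}\,\big(1-\E[z^A]\big)^2dz
=4\int_{1/2}^1\frac{(1-s)^3(2s-1)}{s^6}\,ds
=4\int_0^1u^3(1-u)\,du=\frac15 .
\]

\emph{Step 3: the size-biased tree.} Let $\P^*$ have density $Z_k$ with respect to $\P$ on the slots of generations less than $k$. We use its spine description \cite{LPP}. Each generation has one \emph{special} vertex, whose slot is biased by its width, and the next special vertex is a uniform child of it. The other slots are independent and unbiased. Given the tree up to generation $k$, the special vertex is uniform in that generation. We claim that the averages of the $\varphi_k$ converge to $1/5$, $\P^*$-almost surely.

Almost surely, the special vertex is outside $G_k$ for infinitely many $k$. Indeed, at each generation there is a fixed positive probability that the special slot is a quadrilateral whose diagonal joins the ends of the base, and that the middle base vertex becomes special.

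At a stopping time $\sigma$ at which the special vertex $v$ is outside $G_\sigma$, we start a \emph{trial}. Let $J_\sigma$ be the arc of all other vertices of generation $\sigma$, and let $J_{k+1}$ be the union of the bases of the slots of $J_k$. Then $G_k\subset J_k$. The trial \emph{fails} at the first $k$ for which $J_k$ contains the special vertex.

Until then, the complement of $J_{k+1}$ consists of the children of the complement of $J_k$, except the last one. It is thus an arc of descendants of $v$, determined by the subtree of $v$ without reference to the spine. A failure in generation $\sigma+j$ requires the special vertex to be one prescribed descendant of $v$. Given the past at time $\sigma$, this has probability at most
\[
\E^*[1/Z_j]=\P(Z_j>0)=(j+1)^{-2}.
\]
So a trial fails with probability at most $\pi^2/6-1<1$. We start a new trial after each failure. Almost surely, one of them never fails.

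For each trial we use a fresh copy of the model of Step~1, started at time $\sigma$. As long as the trial has not failed, we number the non-special vertices of generation $k$ consecutively, in such a way that $J_k=\{1,\dots,M_k\}$, and we give vertex $i$ the slot $\omega_k(i)$.

Consider the trial which never fails. After the first time at which $M_k=1$, the set $G_k$ contains both ends of $J_k$. From then on, $|G_k|=1$ if and only if $M_k=1$. By the argument above, the probability that a given trial has not failed and that the special vertex is within $\sqrt j$ positions of $J_{\sigma+j}$ is at most $2\sqrt j/(j+1)^2$. This is summable. So is the probability that one of the two runs of trivial slots next to $J_{\sigma+j}$ is longer than $\sqrt j-1$. By the Borel--Cantelli lemma, the slots defining $A$ and $A'$ are eventually slots of the tree. Hence $\varphi_k=\tilde\varphi_k$ for all large $k$, which proves the claim.

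\emph{Step 4: conditioning on survival.} For an event $H$ depending on the slots of generations less than $k$, and $\delta>0$,
\[
\P(H\mid Z_k>0)\le\P(Z_k\le\delta k^2\mid Z_k>0)+\frac{(k+1)^2}{\delta k^2}\,\P^*(H).
\]
By \eqref{eq:fk}, $\E[(1-1/(\delta k^2))^{Z_k}\mid Z_k>0]\to1-(1+\sqrt\delta)^{-2}$. So the first term is at most $C\sqrt\delta$ for large $k$, and the lemma follows from Step~3.
\end{proof}

\section{Rescaling: proof of Theorem~\ref{th:scaling}}
\label{sec:scaling}

Let $\P_N^t$ be the conditional law in Theorem~\ref{th:scaling}. By Theorem~\ref{th:finite}, the conditioning event has probability $e^{-2t}$, and under $\P_N^t$ the law of $T_\tau$ is at most $e^{2t}\nu_N$ for every $\tau\le t$. By Lemma~\ref{lem:reversal}, $T_\tau^*=T_{t-\tau}$ is the splitting process started from $\nu_N$.

\begin{lemma}\label{lem:two}
Under $\P_N^t$, choose two independent uniform corners of $T_t$, and let $D^*_\tau$ be their distance in $T_\tau^*$. Then $(D_t^*-e^{t/5}D_0^*)/m\to0$ in probability.
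\end{lemma}

\begin{proof}
Let $\sigma$ be the first time at which $|T^*_\tau|>KN$ or $D^*_\tau>Km$. Both quantities are non-decreasing. By Facts~\ref{fact:count} and~\ref{fact:sphere}, applied to $T_0$, the probability of $\sigma\le t$ is small when $K$ is large, uniformly in $N$.

Given the trajectory, each pair of corners is chosen with probability at most $(6N-12)^{-2}$. So on $\{\tau<\sigma\}$, the law of $T_\tau^*$ with its two corners is at most $CK^2e^{2t}\Q_N$. Writing $\Phi_\tau$ for the corresponding value of $\Phi$, Proposition~\ref{prop:static} gives
\[
\E\int_0^{t\wedge\sigma}|\Phi_\tau-D^*_\tau/5|\,d\tau=o(m).
\]
The process $D^*$ has unit jumps, with intensity $\Phi_\tau$. The martingale $D^*_\tau-D_0^*-\int_0^\tau\Phi$, stopped at $t\wedge\sigma$, thus has variance at most $Km+1$. By Doob's inequality,
\[
\sup_{\tau\le t\wedge\sigma}\Big|D^*_\tau-D_0^*-\frac15\int_0^\tau D^*\Big|=o(m)
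\]
in probability. Gr\"onwall's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:net}
Let $t\le t_0$ and $\ep,\eta>0$. There is $k$ such that the following holds with $\P^t_N$-probability at least $1-\eta$, for large $N$. Among $k$ independent uniform corners of $T_0$, those which survive until time $t$ are $\ep m$-dense in $T_0$.
\end{lemma}

\begin{proof}
In the UIPT, $p=\P(\zeta>t\mid T_0)$ is almost surely positive. Indeed, given $T_0$, some finite set $I\supset B_1$ is with positive probability an island which is not enclosed by a dangerous cycle disjoint from it. This remains true if all vertices of $I$ are made silent, and the root then survives.

The conditioning event has fixed probability, so we may estimate exceptional events without conditioning. Let $\eta'>0$. By Fact~\ref{fact:sphere}, there are $K$ and $\delta>0$ such that, with probability at least $1-\eta'$, the triangulation $T_0$ is covered by $K$ balls of radius $\ep m/2$, each containing a proportion at least $\delta$ of the corners. Choose $p_0>0$ with $\P(p<2p_0)<\eta'\delta/8$. Then choose $k$ so large that $K(1-p_0)^{\delta k/4}<\eta'$, and that with probability at least $1-\eta'$ each of these balls receives at least $\delta k/2$ of the corners $\rho_1,\dots,\rho_k$.

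We now apply Lemma~\ref{lem:coupling}. Given $T_0$ and the corners, the events $S_i$ are independent if the balls $B_{R'}(\rho_i)$ are disjoint. Let $p_i$ be their conditional probabilities. For large $R$, $R'$ and $N$, the law of $p_i$ is close to that of $p$, so that $\P(p_i<p_0)<\eta'\delta/4$. By Markov's inequality, with probability at least $1-\eta'$, at most $\delta k/4$ indices have $p_i<p_0$.

Outside an event of probability $C\eta'$, each covering ball therefore contains a corner $\rho_i$ for which $S_i$ occurs. On $\{|T_t|\ge N\}$, Lemma~\ref{lem:coupling} shows that with high probability $S_0$ occurs and all these corners survive. It remains to take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scaling}]
Suppose first that $t\le t_0$. The statement on sizes follows from Corollary~\ref{cor:limit}, since $\theta=e^{-4t/5}$. For distances, take $k$ corners as in Lemma~\ref{lem:net}. Given the trajectory, those which survive are independent uniform corners of $T_t$. By Lemma~\ref{lem:two}, with high probability every pair of them satisfies $|d_t-e^{-t/5}d_0|\le\ep m$. Since $\pi_t$ is $1$-Lipschitz, Lemma~\ref{lem:net} extends this to all pairs of vertices of $T_0$, with error at most $5\ep m$.

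For general $t$, divide $[0,t]$ into intervals of length $t'\le t_0$. By Theorem~\ref{th:finite}, the law of the trajectory on each of them is at most $e^{2t}\P_N^{t'}$. The conclusion thus holds on each interval, and we compose the maps.
\end{proof}

\section{Trees: proof of Theorem~\ref{th:trees}}
\label{sec:trees}

We follow Sections~\ref{sec:finite} and~\ref{sec:infinite}. Give a rooted plane tree with $n\ge1$ edges the weight $\nu(T)=4^{-n}$. The rate of absorption along a given edge is \eqref{eq:g}, now with $\psi(z)=4(1-z)/(2-z)^2$. This function decreases from $1$ to $0$, so each vertex again moves at rate at most one.

A splitting of a vertex $w$ of degree $d$ is specified by a corner of $w$ and by the number $j\in\{0,\dots,d\}$ of edges following this corner which are given to $u$. Then $\deg u=j+1$, and the splitting has rate $g(j+1)/4$. The splitting rate of $w$ minus its absorption rate is
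\[
\frac d4\sum_{j=0}^dg(j+1)-d\,g(d)
=d\int_0^1\frac{1-z^{d-1}(2-z)^2}{(2-z)^2}\,dz=\frac d2-1 .
\]
These numbers sum to $-1$ over any tree. The splitting process does not explode, since its rates grow linearly. The proof of Lemma~\ref{lem:reversal} thus gives $\nu P_t=e^{-t}\nu$.

The infinite tree has one end. For any $t$, its infinite ray contains infinitely many edges whose endpoints are both silent during $[0,t]$, and each of them cuts off an island. No erasure can occur, so islands evolve autonomously. This defines the process at all times.

The analogue of Fact~\ref{fact:local} holds for uniform plane trees \cite{Aldous}. In the absence of erasures, Lemma~\ref{lem:coupling} is then immediate, and Corollary~\ref{cor:limit} follows as before, with oriented edges in place of corners. The trees with $n$ edges have total weight asymptotic to a multiple of $n^{-3/2}$. So \eqref{eq:theta} becomes
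\[
e^{-t}\,\E[F(T_0)]=\theta^{1/2}\,\E[F(T_t);\,\zeta>t].
\]
Hence $\theta=e^{-2t/3}$, and the theorem follows. \qed

\appendix
\section{Uniform triangulations}

Let $q_n$ be the number of rooted triangulations with $n$ vertices. Let $\Pi_p$ be the sum of $x^{\#\text{inner vertices}}$ over the simple triangulations of a fixed $p$-gon, with $\Pi_2=1$. The following formulas go back to Tutte and Brown; see \cite[Section~2.1]{AS}.

\begin{fact}\label{fact:count}
We have $q_n\sim c\,x^{-n}n^{-5/2}$ for some $c>0$, and
\[
\Pi_{\ell+2}=\frac{2\,(2\ell)!}{\ell!\,(\ell+2)!}\Big(\frac{16}9\Big)^\ell,\qquad\ell\ge0 .
\]
\end{fact}

\begin{fact}[\cite{AS} and {\cite[Lemma~2.1]{Stufler}}]\label{fact:local}
The triangulations $U^n$ converge locally to the UIPT, which has one end. Moreover, the proportion of the corners of $U^n$ with a given ball of radius $R$ converges in probability to the corresponding probability for the UIPT. Equivalently, the neighbourhoods of finitely many independent uniform corners converge jointly to independent copies of the UIPT.
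\end{fact}

\begin{fact}[{\cite[Theorem~1.1]{ABA}}]\label{fact:sphere}
Equip the vertex set of $U^n$ with the graph distance multiplied by $(3/(4n))^{1/4}$ and with the uniform measure. It converges in law, in the Gromov--Hausdorff--Prokhorov sense, to the Brownian sphere, which is compact and whose measure has full support.
\end{fact}

\begin{lemma}\label{lem:peierls}
The following bounds hold in $U^n$, for all $n\ge3$ and $L,R\ge1$.
\begin{enumerate}
\item The expected number of subtrees with $L$ edges containing the root edge is at most $C^L$.
\item Consider the cycles of length $L$ which separate the root face from the face of an independent uniform corner, and have at least $R$ vertices on each side, the cycle included. Their expected number is at most $C^LR^{-1/2}$.
\item The largest sum $X_L$ of degrees along a geodesic of length at most $L$ starting from the root vertex satisfies $\E X_L^2\le CL^2$.
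\end{enumerate}
In the UIPT, the first bound also holds, and the expected number of cycles of length $L$ enclosing the root face is at most $C^L$.
\end{lemma}

\begin{proof}
1. For $L\ge2$, cut along the subtree and join a new vertex to the $2L$ corners of the hole. This gives a simple triangulation with $n+L$ vertices. Root it at the new vertex, in the face along the left copy of the root edge. Together with the shape of the subtree as a rooted plane tree, it determines the original data. The expectation is thus at most $4^Lq_{n+L}/q_n\le C^L$.

2. Cut along the cycle and close each side with a new vertex. We obtain two simple triangulations with $k,k'>R$ vertices, where $k+k'=n+L+2$. Each is rooted at one of the two given corners, and a second corner in each records the gluing. Since $\max(k,k')\ge n/2$, the expectation is at most
\[
\sum_{k,k'}\frac{6kq_k\cdot6k'q_{k'}}{(6n-12)\,q_n}\le C^Ln^{3/2}\sum_{k,k'}(kk')^{-3/2}\le C^LR^{-1/2}.
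\]

3. Suppose that $X_L\ge KL$ with $K\ge12$. The corresponding geodesic and the root edge form a tree with at most $L+2$ vertices. A vertex is adjacent to at most three vertices of a geodesic, so this tree has at least $(K/3-3)L$ outer neighbours. Attaching $L$ of them as leaves produces at least $(K/3-3)^L$ subtrees with at most $2L+1$ edges. By the first part, $\P(X_L\ge KL)\le(C/K)^L$. This proves the claim for $L\ge3$, and for smaller $L$ by monotonicity.

The statements on the UIPT follow from local convergence and Fatou's lemma, since a uniform corner lies outside any fixed ball with high probability.
\end{proof}

\end{document}
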